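\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{PC}{Point--Circle Law}
\newtheorem*{ND}{Nesting Dichotomy}
\newtheorem*{SR}{Square Root Law}
\newtheorem*{EG}{Entropy Gap}
\newtheorem*{PCE}{Point--Circle Law for exact measures}
\numberwithin{equation}{section}

\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\XX}{\mathcal X}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Point--Circle Law]{The Point--Circle Law\\ for Disconnected Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational map with disconnected Julia set acts on the space of its Julia components.
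We prove that for every ergodic measure of positive entropy on this space,
either almost all components are points or almost all components are Jordan curves.
Nothing is assumed about the critical orbits.
For the measure of maximal entropy, the curves occur exactly when the components are nested.
We also show that the non-degenerate components carry at most half of the entropy of the map.
\end{abstract}

\maketitle

\section{Introduction}

A disconnected Julia set has uncountably many components,
and it is a basic problem of rational dynamics to describe the wandering ones.
For polynomials they are points. This is the Branner--Hubbard Conjecture \cite{BH},
proved by Qiu--Yin \cite{QY} and Kozlovski--van Strien \cite{KS}.
For rational maps they can also be Jordan curves, as McMullen discovered \cite{McM}.
Pilgrim and Tan \cite{PT} proved that for a geometrically finite map,
every wandering component is a point or is eventually mapped onto a Jordan curve.

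Much less is known when the critical points are allowed to recur.
Cui, Peng and Yang \cite{CPY} showed that in degree three,
a wandering component eventually has at most two complementary components.
Recently Zeng \cite{Z} proved, in every degree, that a wandering component is a point
if it meets the boundary of a Fatou domain.
This leaves the buried components, and in the absence of a completely invariant Fatou domain
one expects these to be the typical ones.
In this paper we determine the typical component, buried or not, for every rational map.

Throughout, $f$ is a rational map of degree $d\ge 2$ with disconnected Julia set $J$.
The word {\it component}, used alone, means a component of $J$.
Collapsing each component to a point, we obtain a totally disconnected compact metrizable space $\XX$.
The projection $\pi: J\to\XX$ semi-conjugates $f$ to a continuous map $f_*:\XX\to\XX$.
All our measures are Borel probability measures.

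\begin{PC}
Let $m$ be an ergodic $f_*$-invariant measure on $\XX$ with positive entropy.
Then either $m$-almost every component is a point,
or $m$-almost every component is a Jordan curve.
\end{PC}

Thus the Pilgrim--Tan alternative holds for an arbitrary rational map
outside a set of components that no ergodic measure of positive entropy can see.
We do not decide whether this exceptional set contains any wandering components.
Some measures of zero entropy are treated in \S\ref{variations}.

For the measure of maximal entropy $\mu$ of $f$, one can tell from the topology of $J$ which case occurs.
Call $J$ {\it nested} if among any three components, one separates the other two.

\begin{ND}
If $J$ is nested, then no component is a point, and $\mu$-almost every point of $J$
lies in a component which is a Jordan curve.
If $J$ is not nested, then the point components form a dense $G_\delta$ subset of $J$ of full $\mu$-measure.
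\end{ND}

For polynomials, the full measure statement is due to DeMarco and McMullen \cite{DM}.
Point components have also been produced by means of the Ahlfors Islands Theorem \cite{Do,Be}.
Nested Julia sets play a similar exceptional role in Luo's work on hyperbolic components \cite{Luo},
from which we borrow the name, and there is a non-archimedean counterpart in \cite{FRL}.

Our last result concerns all non-degenerate components at once, exceptional or not.
A {\it cut} $\Gamma$ is a finite union of disjoint smooth Jordan curves in the Fatou set.
The {\it word of length $n$} of a component $K$ is the list of the components of $\Chat\sm\Gamma$
that contain $K, f(K),\dots,f^{n-1}(K)$.

\begin{SR}
For every cut and every $\eps>0$ there is a constant $C$ such that, for all $n$,
the components of diameter at least $\eps$ have at most $C d^{n/2}$ different words of length $n$.
Consequently, every ergodic measure on $\XX$ with entropy greater than $\frac12\log d$
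is carried by point components.
\end{SR}

Combined with the Dichotomy, this gives:

\begin{EG}
If $J$ is not nested then $h_{\rm top}(f_*)=\log d$.
If $J$ is nested then $0<h_{\rm top}(f_*)\le\frac12\log d$.
\end{EG}

\medskip\noindent{\bf A simple example.}
For small $\lambda\ne0$, the Julia set of $z^2+\lambda z^{-3}$ is a Cantor set of circles \cite{McM}.
It is nested, and $f_*$ is the full shift on two symbols, with entropy $\log 2<\frac12\log5$.
More generally, if $N\ge2$ and $\sum_{i=1}^N 1/d_i<1$, there is a map of degree $\sum d_i$
whose Julia set is a Cantor set of circles permuted by the full shift on $N$ symbols \cite{HP,QYY}.
For $d_i=N+1$ the degree is $N(N+1)$ and the entropy of $f_*$ is $\log N$.
So the coefficient $\frac12$ cannot be lowered.

\medskip
The proofs build on several classical ideas.
The count of pullbacks that meet critical points goes back to Lyubich \cite{L}
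and Freire--Lopes--Ma\~n\'e \cite{FLM}, and regular backward orbits come from Lyubich--Minsky \cite{LM}.
Here they are applied to whole components instead of points.
Parametrizing a component by successive lifts of a core curve is the standard method for
expanding systems of annuli, see \cite{PT,CPT}; we replace uniform expansion by recurrence.
The Square Root Law uses Gromov's bound on the area of an orbit graph \cite{G}.
It also uses the principle that the cost of separating many large continua is quadratic in their number,
which in a much deeper form is the Quasi-Additivity Law of Kahn and Lyubich \cite{KL}.
We need only an elementary version, proved in \S\ref{sqrt}.

Distances and derivatives are measured in the spherical metric of area $4\pi$.
Background from plane topology and ergodic theory is collected in the Appendix.

\section{Point--Circle Law}\label{pc}

\subsection{Outline of the proof}
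All but countably many components have one or two complementary components.
So a typical component has small neighborhoods that are disks or annuli.
We pull such a neighborhood back along a random backward orbit of components.

The $j$-th pullback can contain a critical point only if its word is one of at most $2d-2$ prescribed words.
When the entropy is positive, a typical word is exponentially unlikely, so this happens only finitely often.
After shrinking the neighborhood it never happens (\S\S\ref{words}--\ref{regular}).

If the neighborhood is a disk, the pullbacks are univalent and shrink,
and recurrence forces the component to be a point (\S\ref{disks}).
If it is an annulus, the pullbacks are coverings of unbounded degree.
They become thin, and by recurrence some of them return inside the original annulus.
This presents the component as the intersection of a tower of annuli.
The $i$-th floor of the tower is contracted by $2^{-i}$,
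while the winding of the next floor inside it is at most $e^{o(i)}$, by the Ergodic Theorem.
Hence the core curves converge uniformly (\S\ref{towers}).
The component is then locally connected, and Moore's Triod Theorem shows
that it is almost surely a Jordan curve (\S\ref{annuli}).

\subsection{Cuts and words}\label{words}
Let $\Gamma$ be a cut. The word $w_n(Q)$ of length $n$ makes sense for every connected set $Q\subset \Chat$
such that $Q,\dots,f^{n-1}(Q)$ are disjoint from $\Gamma$.
For a word $w$ of length $n$, put
$$
   [w]=\{K\in\XX:\ w_n(K)=w\}.
$$
The words of length one define a finite clopen partition of $\XX$.
We write $h(m,\Gamma)$ for the entropy of $(f_*,m)$ with respect to this partition.
By Lemma \ref{separation}(i), these partitions can be taken arbitrarily fine. Hence
\begin{equation}\label{sup}
   h(m)=\sup_\Gamma h(m,\Gamma).
\end{equation}

\begin{lem}\label{orbit of cut}
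Let $G$ be the closure of $\bigcup_{n\ge0}f^n(\Gamma)$. Then $G\cap J$ is finite.
\end{lem}

\begin{proof}
Each curve of $\Gamma$ is a compact subset of a Fatou domain,
and by Sullivan's Theorem this domain is eventually periodic.
We use the classification of periodic domains \cite{M}.
If the curve lands in an attracting or parabolic basin, its iterates converge uniformly to a cycle.
If it lands in a cycle of rotation domains, its iterates stay in a compact subset of their union.
So $G\cap J$ consists of finitely many parabolic cycles.
\end{proof}

\subsection{Regular orbits}\label{regular}
Let $m$ be an ergodic $f_*$-invariant measure without atoms.
Note that an ergodic measure with an atom is carried by a cycle, and so has zero entropy.

Let $\widehat\XX$ be the space of two-sided orbits
$$
   \widehat K=(K_n)_{n\in\Z},\qquad K_n\in\XX,\quad f(K_n)=K_{n+1}.
$$
Let $S$ be the shift, $(S\widehat K)_n=K_{n+1}$, and let $\widehat m$ be the $S$-invariant lift of $m$.
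Both $S$ and $S^{-1}$ are ergodic with respect to $\widehat m$.

Given $\widehat K$ and a domain $A\supset K_0$, let $A_{-j}$ be the component of $f^{-j}(A)$ containing $K_{-j}$.
We say that $A$ is {\it unbranched along $\widehat K$} if no $A_{-j}$ with $j\ge1$ contains a critical point of $f$.
In this case each $f^j:A_{-j}\to A$ is a finite covering map, though not necessarily of degree one.
Every smaller domain containing $K_0$ is then unbranched as well.
The orbit $\widehat K$ is {\it regular} if some domain $A\supset K_0$ is unbranched along it.

\begin{prop}\label{ae regular}
If $h(m)>0$, then $\widehat m$-almost every orbit is regular.
\end{prop}

\begin{proof}
By (\ref{sup}), there is a cut $\Gamma$ with $h=h(m,\Gamma)>0$.
The word $w_j(K_{-j})$ records the positions of $K_{-j},\dots,K_{-1}$,
and it takes a given value $w$ with probability $m[w]$.
Apply the Shannon--McMillan--Breiman Theorem to $S^{-1}$.
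With $\eps_j=e^{-hj/2}$, almost every orbit satisfies
\begin{equation}\label{rare}
   m[w_j(K_{-j})]\le\eps_j\quad\text{for all large } j.
\end{equation}

Call a word of length $j$ {\it critical} if it equals $w_j(c)$ for some critical point $c\in\Chat$
for which this word is defined. There are at most $2d-2$ critical words of each length.
So the probability that $w_j(K_{-j})$ is critical and satisfies $m[w_j(K_{-j})]\le\eps_j$
is at most $(2d-2)\eps_j$. These probabilities are summable.
By the Borel--Cantelli Lemma and (\ref{rare}), for almost every $\widehat K$ there is $j_0$ such that
\begin{equation}\label{noncritical}
   w_j(K_{-j})\ \text{is not critical for any } j>j_0 .
\end{equation}

Only countably many components meet the set $G$ of Lemma \ref{orbit of cut}
or the forward orbit of a critical point.
Since $m$ has no atoms, we may assume that $K_0$ is not one of them.
Choose a domain $A\supset K_0$ disjoint from $G$ and from the finitely many points $f^j(c)$,
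where $c$ is critical and $1\le j\le j_0$.

Suppose that some $A_{-j}$, $j\ge1$, contains a critical point $c$. Then $f^j(c)\in A$, so $j>j_0$.
Each $A_{-i}$ is disjoint from $\Gamma$, because $f^i(\Gamma)\subset G$.
Hence the connected set $A_{-j}$ has a word of length $j$, and
$$
   w_j(c)=w_j(A_{-j})=w_j(K_{-j}).
$$
This contradicts (\ref{noncritical}).
\end{proof}

\subsection{Non-separating components}\label{disks}

\begin{prop}\label{point case}
Suppose that with positive probability, $\widehat K$ is regular and $\Chat\sm K_0$ is connected.
Then $m$-almost every component is a point.
\end{prop}

\begin{proof}
Take such an orbit. Since $\Chat\sm K_0$ is a simply connected domain, it is exhausted by closed Jordan disks.
So there is a Jordan domain $A\supset K_0$ that is unbranched along $\widehat K$.
The coverings $f^j:A_{-j}\to A$ are then conformal isomorphisms.
Apply Lemma \ref{expansion} to a smooth closed disk in $A$ containing $K_0$.
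It shows that $\diam K_{-j}\to0$.

On the other hand, suppose that $m\{K:\diam K\ge\eps\}>0$ for some $\eps>0$.
By ergodicity of $S^{-1}$, almost every orbit has $\diam K_{-j}\ge\eps$ for infinitely many $j>0$.
This is incompatible with the previous paragraph.
\end{proof}

\subsection{Towers of annuli}\label{towers}
In this subsection $B\subset\Chat$ is a closed annulus with smooth boundary.
Fix $L$ such that any two points of $B$ are joined in $B$ by a path of length at most $L$.
An annulus in $B$ is {\it essential} if its core curve is not contractible in $B$.

A {\it tower} over $B$ is a sequence of essential closed annuli $B_i\subset\inter B$, $i\ge0$,
together with smooth covering maps
$$
   g_i:B_i\to B,\qquad \|Dg_i\|\ge2,
$$
which are conformal at every point. Let $d_i$ be the degree of $g_i$.
Put $G_i=g_{i-1}\circ\dots\circ g_0$, and let $R_i$ be the set where $G_i$ is defined
(so $R_0=B$ and $G_0$ is the identity).
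The $R_i$ are nested essential annuli, and $G_i:R_i\to B$ is a covering of degree $d_0\cdots d_{i-1}$.
Lifting a path by $G_i$ divides its length by at least $2^i$. Therefore
\begin{equation}\label{dense}
   \dist\bigl(z,\,G_i^{-1}(y)\bigr)\le 2^{-i}L\qquad\text{for all } z\in R_i,\ y\in B .
\end{equation}

\begin{lem}\label{tower}
If $\sum 2^{-i}d_i<\infty$, then $\bigcap R_i$ is a continuous image of the circle $\T=\R/\Z$.
\end{lem}

\begin{proof}
Identify $B$ with $\T\times[0,1]$ by a diffeomorphism, and let $\gamma(s)=(s,\frac12)$ be the core curve.
The constants $C_1,C_2$ below depend only on this identification.

The preimage $g_i^{-1}(\gamma(\T))$ is a single Jordan curve, essential in $B_i$ and hence in $B$.
Parametrize it by a loop $\gamma_i:\T\to B_i$ such that
$$
   g_i(\gamma_i(s))=\gamma(e_is),\qquad e_i=\pm d_i .
$$
We choose the sign so that $\gamma_i$ is homotopic to $\gamma$ in $B$.
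Since $g_i$ expands, the length of $\gamma_i$ is at most $C_1d_i$.

Lift $\gamma$ and $\gamma_i$ to the strip $\R\times[0,1]$, so that both lifts begin in $[0,1]^2$.
Both lifts commute with the unit translation.
So the straight-line homotopy between them descends to a homotopy
$$
   H_i:\T\times[0,1]\to B,\qquad H_i(\cdot,0)=\gamma,\quad H_i(\cdot,1)=\gamma_i .
$$
Each of its tracks $u\mapsto H_i(s,u)$ has length at most $C_2d_i$.

Let $E_0=1$ and $E_i=e_0\cdots e_{i-1}$. We construct loops $\alpha_i:\T\to R_i$ satisfying
\begin{equation}\label{alpha}
   G_i(\alpha_i(s))=\gamma(E_is).
\end{equation}
Begin with $\alpha_0=\gamma$.
Given $\alpha_i$, lift the homotopy $(s,u)\mapsto H_i(E_is,u)$ by the covering $G_i$, starting from $\alpha_i$.
Let $\alpha_{i+1}$ be the final loop.
Then $G_i(\alpha_{i+1}(s))=\gamma_i(E_is)\in B_i$, and applying $g_i$ gives (\ref{alpha}) for $i+1$.
The lifted tracks have length at most $C_22^{-i}d_i$, so
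$$
   \sup_s\dist\bigl(\alpha_i(s),\alpha_{i+1}(s)\bigr)\le C_2\,2^{-i}d_i .
$$
Hence the $\alpha_i$ converge uniformly to a loop $\alpha$, which lies in $\bigcap R_i$.

The set $G_i^{-1}(\gamma(\T))$ is a circle that covers $\gamma(\T)$ with degree $|E_i|$.
By (\ref{alpha}), the loop $\alpha_i$ traverses the whole of it.
By (\ref{dense}), every point of $\bigcap R_i$ lies within $2^{-i}L$ of $\alpha_i(\T)$.
So $\alpha(\T)=\bigcap R_i$.
\end{proof}

Call a continuum $K\subset\inter B$ an {\it equator} of $B$ if $\Chat\sm K$ has exactly two components
and $K$ separates the two boundary curves of $B$.

\begin{lem}\label{equator}
If $K$ is an equator of $B$ and $g:B'\to B$ is a covering of closed annuli, then $g^{-1}(K)$ is connected.
\end{lem}

\begin{proof}
Exhaust the two complementary components of $K$ by Jordan disks.
This presents $K$ as a decreasing intersection of essential closed annuli in $B$.
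The preimage of each of them is a single annulus, and a decreasing intersection of continua is connected.
\end{proof}

\subsection{Separating components}\label{annuli}

\begin{prop}\label{curve case}
Suppose that with positive probability, $\widehat K$ is regular and $\Chat\sm K_0$ has exactly two components.
Then $m$-almost every component is a Jordan curve.
\end{prop}

\begin{proof}
{\it Choice of an annulus.}
Let $A$ be an open annulus, let $B\subset A$ be an essential closed annulus, both with smooth boundary,
and let $\eta>0$. Denote by $E(A,B,\eta)$ the set of orbits $\widehat K$ such that:
\begin{itemize}
\item $K_0$ is an equator of $B$, and $\dist(K_0,\partial B)>\eta$;
\item $A$ is unbranched along $\widehat K$.
\end{itemize}
This is a Borel set. For the first condition see \S\ref{app components}.
The second depends, for each $j$, only on which of the finitely many components of $f^{-j}(A)$ contains $K_{-j}$.

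Every orbit in the hypothesis belongs to one of these sets,
as one sees by exhausting the two complementary components of $K_0$ by Jordan disks.
Moreover, $\eta$ can be taken rational, and the four boundary curves can be taken from a fixed countable
$C^1$-dense family of smooth Jordan curves.
Hence one of the sets $E=E(A,B,\eta)$ has positive measure. We fix it, and take $L$ as in \S\ref{towers}.

Fix $M>\max(2,L/\eta)$. By Lemma \ref{expansion}, there is an integer $T\ge 1$ such that
\begin{equation}\label{M}
   \|Df^t\|\ge M\quad\text{on } W\cap f^{-t}(B)
\end{equation}
whenever $t\ge T$ and $W$ is a component of $f^{-t}(A)$ on which $f^t$ has no critical points.

\smallskip
{\it Return times.}
By the Ergodic Theorem, almost every orbit $\widehat K$ visits $E$ in forward time with frequency $\widehat m(E)$.
Fix such an orbit, for which in addition no $K_n$ contains a critical point or a simple triod.
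By Lemma \ref{countable} and the absence of atoms, this excludes only a null set.

Keep every $T$-th visit. We obtain times $0\le n_0<n_1<\cdots$ such that
$S^{n_i}\widehat K\in E$ and $n_i/i\to T/\widehat m(E)$.
So the gaps $t_i=n_{i+1}-n_i$ satisfy
\begin{equation}\label{gaps}
   t_i\ge T,\qquad t_i=o(i).
\end{equation}

\smallskip
{\it The tower.}
Let $W_i$ be the component of $f^{-t_i}(A)$ containing $K_{n_i}$.
Since $S^{n_{i+1}}\widehat K\in E$, the map $f^{t_i}:W_i\to A$ is a covering of annuli.
Put
$$
   B_i=W_i\cap f^{-t_i}(B),\qquad g_i=f^{t_i}|B_i .
$$
Then $g_i:B_i\to B$ is a covering of closed annuli, of degree $d_i\le d^{t_i}$.

By Lemma \ref{equator}, the set $g_i^{-1}(K_{n_{i+1}})$ is connected.
It lies in $J$ and contains the component $K_{n_i}$. Hence
\begin{equation}\label{full preimage}
   g_i^{-1}(K_{n_{i+1}})=K_{n_i}.
\end{equation}
Given $z\in B_i$, join $g_i(z)$ to $K_{n_{i+1}}$ by a path in $B$ of length at most $L$,
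and lift this path starting at $z$.
By (\ref{M}) and (\ref{full preimage}), we get $\dist(z,K_{n_i})\le L/M<\eta$.
Since $S^{n_i}\widehat K\in E$, it follows that $B_i\subset\inter B$.
The annulus $B_i$ contains the equator $K_{n_i}$ of $B$, so it is essential.
Thus the maps $g_i$ form a tower over $B$.

We claim that $\bigcap R_i=K_{n_0}$.
Indeed, (\ref{full preimage}) gives $G_i^{-1}(K_{n_i})=K_{n_0}$ for all $i$.
So $K_{n_0}\subset R_i$, and by (\ref{dense}) every point of $R_i$ lies within $2^{-i}L$ of $K_{n_0}$.

\smallskip
{\it Conclusion.}
By (\ref{gaps}), we have $\sum2^{-i}d_i\le\sum2^{-i}d^{\,t_i}<\infty$.
By Lemma \ref{tower}, $K_{n_0}$ is a continuous image of the circle, and so is locally connected.
A non-degenerate locally connected continuum without simple triods is an arc or a Jordan curve
\cite[Ch.~VIII]{N}. Since $K_{n_0}$ separates the sphere, it is a Jordan curve.

Finally, $K_0$ is a component of $f^{-n_0}(K_{n_0})$ containing no critical points of $f^{n_0}$.
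So it is a connected finite cover of a Jordan curve, and hence a Jordan curve itself.
\end{proof}

\subsection{Completion of the proof of the Point--Circle Law}\label{completion}
By Lemma \ref{countable}, a measure without atoms is carried by the components
with at most two complementary components.
So Propositions \ref{point case} and \ref{curve case} give:

\begin{prop}\label{criterion}
Let $m$ be ergodic and without atoms. If the regular orbits have positive $\widehat m$-measure,
then either almost every component is a point or almost every component is a Jordan curve.
\end{prop}

If $h(m)>0$, then $m$ has no atoms, and Proposition \ref{ae regular} verifies the remaining hypothesis. \qed

\subsection{Point--Circle Law: Variations}\label{variations}

\subsubsection{Exact measures}\label{exact}
An $f$-invariant measure $\nu$ on $J$ is {\it exact} if the tail $\sigma$-algebra
$\bigcap_n f^{-n}(\mathcal B)$ is trivial mod $0$, where $\mathcal B$ is the Borel $\sigma$-algebra.
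For such measures the entropy assumption takes care of itself.

\begin{PCE}
Let $\nu$ be an exact measure that is not carried by a single component.
Then $\pi_*\nu$ is ergodic and has positive entropy.
Hence either $\nu$-almost every point is a component,
or $\nu$-almost every point lies in a component which is a Jordan curve.
\end{PCE}

\begin{proof}
The measure $m=\pi_*\nu$ is ergodic, being a factor of $\nu$.
If $h(m)=0$, then $f_*$ is invertible mod $0$ (\S\ref{app ergodic}).
So the $\pi$-preimage of every Borel subset of $\XX$ belongs, mod $0$, to the tail $\sigma$-algebra.
Then $m$ takes only the values $0$ and $1$, and is a point mass.
\end{proof}

\subsubsection{Positive entropy on the Julia set}
{\it Let $\nu$ be an ergodic $f$-invariant measure on $J$ with positive entropy,
not carried by a cycle of components. Then either $\nu$-almost every point is a component,
or $\nu$-almost every point lies in a component with exactly two complementary components.}

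To see this, note that $m=\pi_*\nu$ has no atoms. If $h(m)>0$, the Law applies. So let $h(m)=0$.
Suppose that $f(K)$ is non-separating and contains no critical values.
Then it has a disk neighborhood without critical values, so $K$ is non-separating and $f|K$ is injective.
By ergodicity, the non-separating components therefore have measure $0$ or $1$.
If they had measure $1$, then $f$ would be invertible mod $0$, since $f_*$ is.
This is impossible for a measure of positive entropy (\S\ref{app ergodic}).

\subsubsection{Zero entropy}
Proposition \ref{criterion} also applies to an ergodic measure $m$ without atoms
in each of the following situations.

\smallskip\noindent $\bullet$
For some cut, (\ref{rare}) holds almost surely with some summable sequence $\eps_j$.
The proof of Proposition \ref{ae regular} used nothing else.
So exponential decay of the measures of typical words can be relaxed to decay like $j^{-1-\delta}$.

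\smallskip\noindent $\bullet$
The components disjoint from the closure of the postcritical set have positive measure.
Every orbit for which $K_0$ is such a component is regular.

\section{Nesting Dichotomy}

\subsection{Clean disks}
A {\it clean disk} is a closed Jordan disk that meets $J$ and has a smooth boundary lying in the Fatou set.
A component that meets a clean disk is contained in it.

\begin{lem}\label{many disks}
If $J$ is not nested, then there exist arbitrarily large families of pairwise disjoint clean disks.
\end{lem}

\begin{proof}
Take three components $K^1,K^2,K^3$, none of which separates the other two.
Lemma \ref{separation}(ii) gives a clean disk $D_1\supset K^1$ disjoint from $K^2\cup K^3$.
The disk $D_1$ is connected and misses $K^2$, so $D_1\cup K^3$ lies in one component of $\Chat\sm K^2$.
Hence there is a clean disk $D_2\supset K^2$ disjoint from $D_1\cup K^3$.
In the same way we find a clean disk $D_3\supset K^3$ disjoint from $D_1\cup D_2$.

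Now suppose that $D_1,\dots,D_k$ are disjoint clean disks, with $k\ge3$. We will find $k+1$ of them.
After a small perturbation, the curves $\partial D_i$ contain no critical values.
Let $\Sigma=\Chat\sm\bigcup D_i$.
The curves of $f^{-1}(\partial\Sigma)$ cut the sphere into pieces.
Consider the dual tree, with a vertex for each piece and an edge for each curve.

A piece lying over $\Sigma$ has at least $k$ boundary curves.
So every leaf of the tree lies over some $D_i$, and the closures of the leaves are disjoint clean disks.
The number of leaves is $2+\sum(v-2)$, where the sum is over the vertices of valence $v\ge3$.
This exceeds $k$ unless $f^{-1}(\Sigma)$ is connected and has exactly $k$ boundary curves.

In that remaining case, each $f^{-1}(D_i)$ is a single disk, mapped onto $D_i$ with degree $d$.
Then $f$ has at least $k(d-1)>2d-2$ critical points, counted with multiplicity, which is impossible.
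\end{proof}

\subsection{Proof of the Dichotomy}
Suppose that $J$ is nested.
If some component were a point, then its infinitely many iterated preimages would be point components too.
But among three points, none separates the other two. So there are no point components.
The measure $\mu$ is exact and its support is $J$.
By \S\ref{exact}, $\mu$-almost every point lies in a component which is a Jordan curve.

\smallskip
Suppose now that $J$ is not nested.
By Lemma \ref{many disks}, there is a clean disk $D$ that contains no critical values of $f^3$.
Let $A\supset D$ be a slightly larger open disk with the same property.
Following \cite{L,FLM}, we estimate the number $u_n$ of components of $f^{-n}(A)$ on which $f^n$ is univalent.
At most $2d-2$ of these components contain a critical value of $f$,
and each of the others has $d$ univalent preimages. Thus
$$
   u_3=d^3,\qquad u_{n+1}\ge d\,(u_n-2d+2).
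$$
It follows that for $n\ge3$,
$$
   \frac{u_n}{d^n}\ \ge\ 1-(2d-2)\sum_{j\ge3}d^{-j}\ =\ 1-\frac2{d^2}\ \ge\ \frac12 .
$$

The corresponding $u_n$ pullbacks of $D$ are disjoint clean disks, each of measure $d^{-n}\mu(D)$.
By Lemma \ref{expansion}, their diameters tend to $0$ uniformly as $n\to\infty$.
Let $J_\eps$ be the union of the components of diameter less than $\eps$. It is an open subset of $J$.
For large $n$ it contains the intersection of $J$ with each of our pullbacks, so
$$
   \mu(J_\eps)\ge\tfrac12\,\mu(D)>0\qquad\text{for every }\eps>0 .
$$
Hence the set of point components, which is the $G_\delta$ set $\bigcap_k J_{1/k}$, has positive measure.
It is completely invariant, so by ergodicity it has full measure.
Since the support of $\mu$ is $J$, it is dense. \qed

\section{Square Root Law}\label{sqrt}

\subsection{A length--area estimate}
The following lemma is valid for any rational map of degree $d\ge2$ and for arbitrary continua in the sphere.

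\begin{lem}\label{length-area}
Let $\eps,\delta\in(0,1]$, and let $Q_1,\dots,Q_N$ be continua of diameter at least $\eps$.
Assume that for any $i\ne l$ there is $j\in[0,n)$ such that
$\dist(f^j(Q_i),f^j(Q_l))\ge\delta$. Then
$$
   N\le C_0\,\eps^{-2}\delta^{-1}d^{\,n/2},
$$
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Let $\rho=\max_{0\le j<n}\|Df^j\|$.
Every path joining two different $Q_i$ has $\rho$-length at least $\delta$. Also,
$$
   \int_{\Chat}\rho^2\ \le\ \sum_{j<n}\int_{\Chat}\|Df^j\|^2\ =\ 4\pi\sum_{j<n}d^j\ \le\ 4\pi d^n .
$$

Suppose that $p\ge2$ of the continua meet a given disk of radius $\eps/8$.
Then each of them meets every concentric circle $\sigma_r$ of radius $r\in[\eps/8,\eps/4]$.
Choosing one point of each on $\sigma_r$, we cut this circle into $p$ arcs of $\rho$-length at least $\delta$.
By the Cauchy--Schwarz inequality,
$$
   (p\delta)^2\le\Bigl(\int_{\sigma_r}\rho\Bigr)^2\le2\pi r\int_{\sigma_r}\rho^2 .
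$$
Dividing by $2\pi r$ and integrating over $r$, we obtain $(p\delta)^2\log2\le8\pi^2d^n$.
Hence $p\le11\,\delta^{-1}d^{n/2}$, and this bound is trivially true for $p\le1$ as well.
It remains to cover the sphere by $O(\eps^{-2})$ disks of radius $\eps/8$.
\end{proof}

\subsection{Proof of the Square Root Law}
Given a cut $\Gamma$, let $\delta=\min(1,\dist(\Gamma,J))$.
Two points of $J$ in different components of $\Chat\sm\Gamma$ are at distance at least $\delta$.
So components with different words of length $n$ satisfy the separation hypothesis of Lemma \ref{length-area}.
This proves the first assertion.

Let $m$ be ergodic and not carried by point components.
Then the set $\XX_\eps=\{K:\diam K\ge\eps\}$ has positive measure for some $\eps>0$.
By the Shannon--McMillan--Breiman Theorem, it meets at least $\exp\bigl(nh(m,\Gamma)-o(n)\bigr)$
cylinders of length $n$. So $h(m,\Gamma)\le\frac12\log d$ for every cut,
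and (\ref{sup}) gives $h(m)\le\frac12\log d$. \qed

\subsection{Proof of the Entropy Gap}
Since $f_*$ is a factor of $f|J$, we have $h_{\rm top}(f_*)\le\log d$.

If $J$ is not nested, then $\pi$ is injective on a Borel set of full $\mu$-measure.
So $h(\pi_*\mu)=h(\mu)=\log d$, and equality holds.

If $J$ is nested, there are no point components.
So every ergodic measure on $\XX$ has entropy at most $\frac12\log d$,
while $h(\pi_*\mu)>0$ by \S\ref{exact}.
The Variational Principle finishes the proof. \qed

\section{Appendix: Components, pullbacks and entropy}

\subsection{Components}\label{app components}
The map $f$ takes every component onto a component,
and the preimage of a component is a finite union of components \cite[\S5.7]{B}.
In particular, $K$ is a point if and only if $f(K)$ is.

Each component is the intersection of the clopen subsets of $J$ that contain it.
So for any open set $O\subset\Chat$, the components contained in $O$ form an open subset of $\XX$.
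It follows that the condition $\diam K<\eps$ is open,
and that the condition of separating two given points of the Fatou set is closed.
Since the Fatou set is dense, the separating components form a Borel set.
By Lemma \ref{countable} below, so do the equators of a given annulus.

\begin{lem}\label{separation}
{\rm (i)} Every finite clopen partition of $\XX$ is refined by the partition associated with some cut.

\noindent{\rm (ii)} Let $K$ be a component, and let $C$ be a compact subset of one component of $\Chat\sm K$.
Then there is a clean disk that contains $K$ and is disjoint from $C$.
\end{lem}

\begin{proof}
(i) Let $J_1,\dots,J_k$ be the corresponding compact subsets of $J$.
Take a smooth function on the sphere that equals $i$ near $J_i$.
Choose a regular value in each interval $(i,i+1)$, and let $\Gamma$ be the union of these level sets.

(ii) Enlarging $C$, we can assume that it is a continuum.
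Take a clopen subset $J_1$ of $J$ that contains $K$ and misses $C$.
Take a smooth function equal to $1$ near $J_1$ and to $0$ near $C\cup(J\sm J_1)$.
A regular level set in between is a finite union of disjoint Jordan curves in the Fatou set,
and it separates $K$ from $C$.
Since $K$ and $C$ are connected and we are on the sphere, one of these curves already separates them.
\end{proof}

A {\it simple triod} is a homeomorphic copy of the letter Y.

\begin{lem}\label{countable}
All but countably many components have at most two complementary components and contain no simple triod.
\end{lem}

\begin{proof}
The first assertion is well known, see \cite{McM,PT}.
If $\Chat\sm K$ has at least three components, choose three points of a fixed countable dense set
that are pairwise separated by $K$.
Another component $K'$ lies in a single component $U$ of $\Chat\sm K$.
Two of the three points lie in the connected set $\Chat\sm U$, so $K'$ does not separate them.
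Thus the triple determines $K$.

The second assertion is Moore's Theorem \cite{Mo}:
any family of pairwise disjoint simple triods in the sphere is countable.
\end{proof}

\subsection{Unbranched pullbacks}
The following is a form of the classical Shrinking Lemma, compare \cite{LM}.

\begin{lem}\label{expansion}
Let $A$ be a hyperbolic domain that meets $J$, let $C\subset A$ be compact, and let $M>0$.
Then there is $T$ with the following property.
If $t\ge T$ and $W$ is a component of $f^{-t}(A)$ on which $f^t$ has no critical points,
then $\|Df^t\|\ge M$ on $W\cap f^{-t}(C)$.
\end{lem}

\begin{proof}
Suppose not. Then there are $t_k\to\infty$, components $W_k$ as in the statement,
and points $z_k\in W_k\cap f^{-t_k}(C)$ with $\|Df^{t_k}(z_k)\|<M$.
Let $p:\mathbb D\to A$ be the universal covering.
Write $f^{t_k}(z_k)=p(\zeta_k)$, with the $\zeta_k$ in a fixed compact subset of $\mathbb D$.
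Lift $p$ to holomorphic maps $\phi_k:\mathbb D\to W_k$ such that
$$
   f^{t_k}\circ\phi_k=p,\qquad \phi_k(\zeta_k)=z_k .
$$

Fix two distinct cycles of $f$ of length at least three.
Near any point of $\mathbb D$ the map $p$ omits one of them, and then so do all the $\phi_k$.
By Montel's Theorem, we can assume that $\phi_k\to\phi$ locally uniformly.
The derivatives of $\phi_k$ at $\zeta_k$ are bounded below, so $\phi$ is not constant.

Take $\zeta\in p^{-1}(J)$, and a disk $\Delta\ni\zeta$ so small that $p(\Delta)$ does not contain $J$.
Then $\phi(\zeta)\in J$.
By Hurwitz's Theorem, a fixed neighborhood $O$ of $\phi(\zeta)$ lies in $\phi_k(\Delta)$ for all large $k$.
Hence $f^{t_k}(O)\subset p(\Delta)$.
But $f^t(O)\supset J$ for all large $t$, because $O$ meets $J$ \cite[\S14]{M}.
\end{proof}

\subsection{Entropy}\label{app ergodic}
The measure $\mu$ was constructed in \cite{L,FLM}.
It is exact, its support is $J$, and $h(\mu)=h_{\rm top}(f)=\log d$ (see also \cite{G}).
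If $f^n$ is injective on a Borel set $Q$, then $\mu(f^n(Q))=d^n\mu(Q)$.

Consider an ergodic transformation and a finite partition, with respect to which it has entropy $h$.
The Shannon--McMillan--Breiman Theorem states that the cylinder of length $n$
containing almost any given point has measure $e^{-nh+o(n)}$.
An invertible transformation and its inverse have the same entropy with respect to any finite partition.
A transformation of zero entropy is invertible mod $0$.
For these facts and for the Variational Principle, see \cite{W,PU}.

Finally, an ergodic measure of positive entropy for a rational map has a countable one-sided generator
of finite entropy \cite{Ma,PU}.
Since an invertible transformation with such a generator has zero entropy,
the map is not invertible mod $0$ with respect to this measure.

\end{document}
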